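# A strongly minimal theory that is not equational

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a strongly minimal theory that is not equational in the sense of Srour. In fact, every countable strongly minimal theory with the definable multiplicity property has such an expansion. It follows that equationality cannot be tested on formulas in one variable, which answers an open question. The construction is a twisted form of the additive cover with which Hrushovski, Palacín and Pillay refuted the canonical base property.

## 1. Introduction

A formula $\varphi(x;y)$ is an *equation* if, in every model, the finite intersections of its instances $\varphi(x,b)$ satisfy the descending chain condition. A theory is *$n$-equational* if every formula $\varphi(x;y)$ with $|x|=n$ is equivalent to a Boolean combination of equations. It is *equational* if this holds for all $n$. These notions are due to Srour [Sr, PS]. They abstract the fact that definable sets in algebraically closed fields are Boolean combinations of closed sets. See [J, JL] for the general theory.

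### Previous results

Equational theories are stable. Examples include one-based stable theories, algebraically closed fields, separably closed fields, and proper pairs of algebraically closed fields (see [MPZ1, CM]). The known stable non-equational theories are:

- the coloured free pseudospace of Hrushovski and Srour [HS], and the further colourings of Martin-Pizarro and Ziegler [MPZ2], which are $\omega$-stable of infinite rank;
- non-abelian free and torsion-free hyperbolic groups (Sela [Se]) and free products (Müller and Sklinos [MS]).

To my knowledge, no example of finite Morley rank was known. It was also unknown whether 1-equationality implies equationality. That question is recorded as open in Section 2 of each of [MPZ1], [MPZ2] and [MS].

### New results

A theory of finite Morley rank has the *definable multiplicity property* (DMP) if Morley rank and degree are definable in families.

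**Theorem A.** *Every countable strongly minimal theory with the DMP has a countable strongly minimal expansion with the DMP that is not equational. In particular, in every characteristic there is a non-equational strongly minimal expansion of an algebraically closed field.*

**Corollary B.** *There is a strongly minimal theory that is 1-equational but not equational. There is an almost strongly minimal theory that is 1-equational but not 2-equational.*

It also follows that a strongly minimal theory need not be Noetherian in the sense of [MPZ3], nor weakly semi-equational in the sense of [CM]. For stable theories, each of these properties implies equationality.

### Method

Hrushovski, Palacín and Pillay [HPP, §3] place a torsor over each element of a field, and retain only the linear relations between these torsors that come from tangent bundles. Their decisive configuration is the incidence relation $a\cdot b=1$, with linearisation
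$$u\cdot b+w\cdot a=0.$$
The resulting cover is uncountably categorical and adds no structure to the field. Its automorphisms over the field are the global solutions of the linear relations.

We use such a cover over the points and planes of 3-space. We replace the linear forms $u,w$ by polynomials and add an inhomogeneous term:
$$h=\gamma(a,b)+u(b)+w(a).$$
Along each line, $\gamma$ is prescribed up to a change of coordinates in the fibres. It is zero except on certain exceptional flags. Exceptional flags are also the source of non-equationality in [HS].

The main difficulty is to show that these prescriptions glue, and glue uniquely. We prove this when the points and planes are restricted to a sufficiently sparse definable set. Ziegler's fusion [Z] supplies such a set. A second fusion turns the cover into a strongly minimal theory, as in Ziegler's proof of Hasson's interpretation theorem [Ha].

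## 2. Preliminaries

Rank and degree mean Morley rank and degree. We write $\operatorname{rk}(a/C)$ for the rank of $\operatorname{tp}(a/C)$.

A countable uncountably categorical theory is $\omega$-stable. Its rank is finite, definable in families and additive, also on imaginary sorts (see [P, Chapter 1]). This has the following standard consequence.

**(D)** Let $X\to Y$ be a definable surjection whose fibres all have the same rank. If $X$ has degree 1, so does $Y$. The converse holds if all fibres have degree 1.

We also use stable embeddedness [CH, Appendix]. Let $P$ be a $\emptyset$-definable set in a large saturated model of a stable theory.

**(SE)** Every definable subset of $P^k$ is definable with parameters from $P$. If $c$ is a finite tuple, every imaginary fixed by all automorphisms fixing $P\cup\{c\}$ pointwise lies in $\operatorname{dcl}^{\rm eq}(P,c)$.

For complete types $p(x;y)$ and $q(x;y)$, write $p\to q$ if for every $k$ there are $(x_i,y_i)_{i<k}$ with
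$$(x_i,y_j)\models p\quad(i\ne j),\qquad (x_i,y_i)\models q.$$
The following criterion is standard; see [MPZ2, §2].

**Lemma 2.1.** *If $p\neq q$ and $p\to q\to p$, then the theory is not equational.*

*Proof.* Suppose $p\to q$, and let $\varphi\in p\setminus q$. By compactness there is an infinite sequence as above. The tuple $x_i$ satisfies $\bigwedge_{j<i}\varphi(x,y_j)$ but not $\varphi(x,y_i)$. So $\varphi$ is not an equation. Thus $p\to q\to p$ implies that $p$ and $q$ contain the same equations, and no Boolean combination of equations separates them. ∎

Following Ziegler, call a countable complete one-sorted theory *good* if it has finite positive rank and the DMP. The next result generalises Hrushovski's fusion [H].

**Fact 2.2** (Ziegler [Z]). *Let $T_1,T_2$ be good theories in disjoint languages $L_1,L_2$, of the same degree and of ranks $n_1,n_2$. Let $n=\operatorname{lcm}(n_1,n_2)$. They have a common good expansion of rank $n$ with the following properties.*

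(a) *Every $L_i$-formula with parameters keeps its degree, and its rank is multiplied by $n/n_i$.*

(b) *Every finite subset $F$ of a model satisfies*
$$\frac n{n_1}\operatorname{rk}_{T_1}(F)+\frac n{n_2}\operatorname{rk}_{T_2}(F)-n|F|\ \ge\ 0.$$

Part (a) is [Z, Theorem 1.1]. Part (b) is the predimension inequality built into its construction; see also the accounts in [W] and [BMPW].

## 3. A sparse geometry of points and planes

### The base theory

Let $T_1$ be the theory of $K^3$, where $K$ is an algebraically closed field of characteristic 0. Let $T_2$ be the theory of $I^6$, where $I$ is a pure infinite set. In each case we name all induced $\emptyset$-definable relations. These theories are good, of degree 1 and of ranks 3 and 6.

Let $T_0$ be their fusion from Fact 2.2, with universe $P$. The diagonal of $I^6$ remains strongly minimal, and $P$ lies in its definable closure. Hence $T_0$ is uncountably categorical.

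We identify $P$ with $K^3$, and $K$ with the first coordinate axis. In $T_0$, an irreducible variety of dimension $d$ over $K$ has rank $2d$ and degree 1.

Let $N\subset P$ be the $T_2$-definable set of elements of $I^6$ whose first two coordinates agree. Then $\operatorname{rk}N=5$. For finite $F\subset N$ we have $\operatorname{rk}_{T_2}(F)\le5|F|$, so Fact 2.2(b) gives
$$|F|\le 2\operatorname{trdeg}(F).\tag{3.1}$$
Here $\operatorname{trdeg}(F)$ is the transcendence degree over $\mathbb Q$ of the coordinates of the points of $F$. In particular, $0\notin N$.

Until the end of Section 4 we work in an arbitrary model of $T_0$.

### Incidence

Let $A$ and $B$ be two disjoint copies of $N$. We call them the two *sides*, and call their elements *vertices*. The set of *edges* is
$$W=\{(a,b)\in A\times B: a\cdot b=1\}.$$
Thus $a\in A$ represents the plane $\{y:a\cdot y=1\}$, and its neighbours are the points of $B$ on that plane.

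A *line* will mean an affine line in $K^3$ that misses the origin. The lines form an irreducible variety of dimension 4, and we code them by tuples from $K$. Each line $\ell$ has a dual line
$$\ell^*=\{x:x\cdot y=1\text{ for all }y\in\ell\},$$
and $\ell^{**}=\ell$. Put
$$A_\ell=A\cap\ell^*,\qquad B_\ell=B\cap\ell,\qquad W_\ell=A_\ell\times B_\ell\subseteq W.$$
The vertices in $A_\ell\cup B_\ell$ are *incident* with $\ell$. A *flag* is a triple $(a,\ell,b)$ with $(a,b)\in W_\ell$.

Duality exchanges the two sides. The following facts are elementary geometry. In them, $\Bbbk$ is an algebraically closed subfield of $K$.

- **(G1)** A line incident with two distinct vertices on the same side, both defined over $\Bbbk$, is defined over $\Bbbk$.
- **(G2)** Two distinct neighbours of a vertex $v$ are incident with a unique common line. That line is incident with $v$.
- **(G3)** Suppose $\ell$ is defined over $\Bbbk$ and incident with $v$. If another line incident with $v$, or a neighbour of $v$ not incident with $\ell$, is defined over $\Bbbk$, then so is $v$.

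### Removing vertices

Fix $m$ so large that a binomial random variable with parameters $(m,1/24)$ is at most 1 with probability $\theta<1/48$. For example, $m=150$ works.

Let $S$ be a finite set of vertices. A line is *$S$-rich* if it is incident with at least $m$ vertices of $S$ on the same side. There are only finitely many $S$-rich lines. Call $v\in S$ *removable* if:

1. $v$ is incident with at most one $S$-rich line; and
2. fewer than $3m$ neighbours of $v$ in $S$ are not incident with that line.

If there is no such line, condition 2 means that $v$ has fewer than $3m$ neighbours in $S$.

**Lemma 3.1.** *Every nonempty finite set $S$ of vertices has a removable vertex.*

*Proof.* We use random sampling, as in the bounds for locally decodable codes in [KT].

Suppose no vertex is removable. Form $R\subseteq S$ by choosing each vertex independently with probability $1/24$. Let $\Bbbk$ be the algebraic closure of the field generated by the coordinates of $R$. By (G1), a given $S$-rich line is defined over $\Bbbk$ with probability at least $1-\theta$.

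We claim that each $v\in S$ is defined over $\Bbbk$ with probability at least $1-2\theta$. There are three cases.

*Case 1: $v$ is incident with at least two rich lines.* Apply (G3) to two of them.

*Case 2: $v$ is incident with exactly one rich line.* At least $3m$ neighbours of $v$ in $S$ are not incident with that line. One of them lies in $R$ with probability at least $1-\theta$. Apply (G3).

*Case 3: $v$ is incident with no rich line.* Divide its neighbours in $S$ into a first set of size $m$ and a second set of size at least $2m$. With probability $1-\theta$, the first set contains two members of $R$. Condition on such an outcome for the first set, and let $\ell$ be the line that two of these members determine. It is incident with $v$ and defined over $\Bbbk$. Since $\ell$ is not rich, more than $m$ members of the second set are not incident with it. One of them lies in $R$ with conditional probability at least $1-\theta$. Apply (G3).

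This proves the claim. Let $U$ be the set of vertices in $S$ not defined over $\Bbbk$. Then $\operatorname{trdeg}(S)\le3|R|+3|U|$. Taking expectations gives
$$\operatorname{trdeg}(S)\le3\left(\tfrac1{24}+2\theta\right)|S|<\tfrac14|S|.$$
But (3.1), applied to the larger side of $S$, gives $\operatorname{trdeg}(S)\ge|S|/4$. ∎

## 4. Gluing along lines

Let $V$ be the $K$-vector space of polynomials in three variables of degree at most $3m$. Products of affine linear polynomials give the following interpolation property.

**(I)** Let $Y\subset K^3$ have at most $3m$ elements, and let $y\in Y$. Some $f\in V$ vanishes on $Y\setminus\{y\}$ but not at $y$. We may also require $f$ to vanish on one given line that does not contain $y$.

In particular, evaluations at up to $3m$ distinct points are linearly independent in $V^*$.

Let $E$ be $W$ or one of the sets $W_\ell$. A function $\gamma:E\to K$ is *trivial* if there are polynomials $u_v\in V$, one for each vertex $v$, such that
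$$\gamma(a,b)=u_a(b)+u_b(a)\qquad\text{for all }(a,b)\in E.$$
No definability is required here.

A *stress* on $E$ is a finitely supported function $\omega:E\to K$ such that, for all $f\in V$,
$$\sum_b\omega(a,b)f(b)=0\ \text{ for each }a,\qquad \sum_a\omega(a,b)f(a)=0\ \text{ for each }b.$$
The stresses form the kernel of a linear map $K^{(E)}\to\bigoplus_vV^*$. The trivial functions form the image of its transpose. Hence
$$\gamma\text{ is trivial}\iff \sum_{(a,b)}\omega(a,b)\gamma(a,b)=0\text{ for every stress }\omega\text{ on }E.\tag{4.1}$$

Let $Z$ be the space of stresses on $W$. Let $Z_\ell\subseteq Z$ be the space of stresses on $W_\ell$, extended by zero.

**Lemma 4.1.** *Let $X'\subseteq X\subseteq A_\ell$ and $Y'\subseteq Y\subseteq B_\ell$ be finite, with $|X'|,|Y'|<m$. Suppose $\alpha:X\times Y\to K$ satisfies the stress conditions at all vertices of $X\setminus X'$ and $Y\setminus Y'$. Then there is $\beta$, supported on $X'\times Y'$, such that $\alpha-\beta\in Z_\ell$.*

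*Proof.* Let $e_X:K^X\to V^*$ and $e_Y:K^Y\to V^*$ be the evaluation maps. Regard $\alpha$ as an element of $K^X\otimes K^Y$. The hypothesis says that
$$(1\otimes e_Y)\alpha\in K^{X'}\otimes V^*,\qquad (e_X\otimes1)\alpha\in V^*\otimes K^{Y'}.$$
Therefore $(e_X\otimes e_Y)\alpha$ belongs to
$$\big(e_X(K^{X'})\otimes V^*\big)\cap\big(V^*\otimes e_Y(K^{Y'})\big)=e_X(K^{X'})\otimes e_Y(K^{Y'}).$$
Choose $\beta\in K^{X'}\otimes K^{Y'}$ with the same image under $e_X\otimes e_Y$.

The element $(1\otimes e_Y)(\alpha-\beta)$ lies in $K^{X'}\otimes V^*$ and is killed by $e_X\otimes1$. By (I), $e_X$ is injective on $K^{X'}$, so this element is zero. Symmetrically, $(e_X\otimes1)(\alpha-\beta)=0$. Thus $\alpha-\beta$ is a stress. ∎

**Proposition 4.2.** $Z=\bigoplus_\ell Z_\ell$.

*Proof.* **The sum is direct.** Suppose $\sum_{\ell\in L}\zeta_\ell=0$, where $L$ is finite and nonempty and $0\ne\zeta_\ell\in Z_\ell$. Let $S$ be the set of endpoints of edges in the supports of the $\zeta_\ell$.

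By (I), a nonzero row of $\zeta_\ell$ has more than $3m$ nonzero entries. So every $\ell\in L$ is $S$-rich. Every edge in one of the supports also lies in another, since the sum is zero. Hence every vertex of $S$ is incident with two $S$-rich lines. This contradicts Lemma 3.1.

**The sum is all of $Z$.** Given a stress, let $S_n$ be the set of endpoints of the edges in its support, where $n=|S_n|$. By Lemma 3.1 there is a chain
$$S_n\supset S_{n-1}\supset\dots\supset S_0=\emptyset,\qquad S_{i-1}=S_i\setminus\{v_i\},$$
with $v_i$ removable in $S_i$. An $S_i$-rich line is $S_j$-rich for every $j\ge i$. Consequently:

$(*)$ Each vertex of $S_n\setminus S_{i-1}$ is incident with at most one $S_i$-rich line.

From now on we consider only edges with both endpoints in $S_n$. Let $E_i$ consist of those edges that have both endpoints in $S_i$ or lie in $W_\ell$ for an $S_i$-rich line $\ell$. Our stress is supported on $E_n$, and $E_0=\emptyset$. It therefore suffices to show that a stress $\omega$ supported on $E_i$ is congruent, modulo $\sum_\ell Z_\ell$, to one supported on $E_{i-1}$.

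For a set $L$ of $S_i$-rich lines, let $E(L)$ consist of the edges that have both endpoints in $S_{i-1}$ or lie in $W_\ell$ for some $\ell\in L$.

First let $L$ contain all $S_i$-rich lines. Each edge of $E_i\setminus E(L)$ joins $v_i$ to one of the fewer than $3m$ neighbours counted in the definition of removability. All other edges of $E_i$ at $v_i$ lead to vertices incident with the rich line at $v_i$, if there is one. By (I), the stress condition at $v_i$ forces $\omega$ to vanish on $E_i\setminus E(L)$. So $\omega$ is supported on $E(L)$.

Now suppose that $\omega$ is supported on $E(L)$, for some set $L$ of $S_i$-rich lines, and that $\ell\in L$ is not $S_{i-1}$-rich. Put
$$X=A_\ell\cap S_n,\quad Y=B_\ell\cap S_n,\quad X'=X\cap S_{i-1},\quad Y'=Y\cap S_{i-1}.$$
Then $|X'|,|Y'|<m$. By $(*)$, every edge of $E(L)$ at a vertex of $X\setminus X'$ or $Y\setminus Y'$ lies in $X\times Y$. So Lemma 4.1 applies to the restriction $\alpha$ of $\omega$ to $X\times Y$. Subtracting $\alpha-\beta\in Z_\ell$ from $\omega$ leaves a stress supported on $E(L\setminus\{\ell\})$.

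Repeat this until only the $S_{i-1}$-rich lines remain. Then $E(L)=E_{i-1}$. ∎

**Corollary 4.3.** *Given arbitrary functions $\chi_\ell:W_\ell\to K$, one for each line, there is $\gamma:W\to K$ such that $\gamma|_{W_\ell}-\chi_\ell$ is trivial for every $\ell$. Any two such functions $\gamma$ differ by a trivial function on $W$.*

*Proof.* Each $\chi_\ell$ defines a linear form on $Z_\ell$. By Proposition 4.2, these forms have a unique common extension to $Z$. By (4.1), the required functions $\gamma$ are exactly the extensions of this form to $K^{(W)}$. Such extensions exist. The difference of two of them vanishes on $Z$, so it is trivial by (4.1). ∎

## 5. Exceptional flags

We next find flags $(a,\ell,b)$ that are exceptional, although the type of $(a,b)$ does not reveal this. Below, $\delta_{ij}$ is the Kronecker delta.

**Lemma 5.1.** *After naming the elements of a suitable countable model of $T_0$, there are a $\emptyset$-definable function $\chi$ from flags to $K$ and a complete type $r$ of edges with the following property. For each $\varepsilon\in\{1,-1\}$, a saturated model contains a line $\ell$ and vertices $a_i\in A_\ell$, $b_i\in B_\ell$ $(i<\omega)$ such that, for all $i,j$,*
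$$(a_i,b_j)\models r,\qquad \chi(a_i,\ell,b_j)=\varepsilon\delta_{ij}.$$

*Proof.* Since $K$ has rank 2, it has a definable subset of rank 1. Work in a large saturated model, over a countable model $M_0$ over which such a subset is defined. We suppress $M_0$ from the notation.

**Step 1: a flag of rank 10.** Choose $b\in N$ of rank 5 and $d\in K^3$ of rank 6 over $b$. Let $\ell$ be the line through them; it misses the origin.

The lines through $b$ form a set of rank 4, and a line has rank 2. Additivity therefore gives $\operatorname{rk}(\ell/b)=4$ and $\operatorname{rk}(d/b\ell)=2$. Thus $\operatorname{rk}(b\ell)=9$. As $\operatorname{rk}(\ell)\le8$, we have $\operatorname{rk}(b/\ell)\ge1$.

If $\operatorname{rk}(b/\ell)=2$, then $b$ and $d$ both realise the unique generic type of a point on $\ell$. This gives $d\in N$, which is impossible. Hence
$$\operatorname{rk}(\ell)=8,\qquad\operatorname{rk}(b/\ell)=1.$$

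The set of lines has degree 1, so $\ell^*$ has the same type as $\ell$. We can therefore choose $a\in A_\ell$ with $\operatorname{rk}(a/\ell)=1$, independent from $b$ over $\ell$. The flag $\xi=(a,\ell,b)$ has rank 10.

Since $a\in N$ and $b$ lies on the plane defined by $a$, we have $\operatorname{rk}(ab)\le5+4=9$. Thus none of $a,\ell,b$ is algebraic over the other two. From each of these three tuples, choose a coordinate that is not algebraic over the other two tuples. Let $f\in K$ be the sum of the three chosen coordinates. Then
$$f\notin\operatorname{acl}(s)\qquad\text{for each }s\in\{(a,\ell),(\ell,b),(a,b)\}.$$

**Step 2: a parameter that depends on the flag but on none of these pairs.** Choose $\lambda,\eta\in K$ of ranks 2 and 1, with $\xi,\lambda,\eta$ independent. Put
$$\mu=f+\lambda\eta,\qquad e=(\lambda,\mu).$$
Then $\operatorname{rk}(e/\xi)=3$. We claim that $\operatorname{rk}(e/s)=4$ for each of the three pairs $s$.

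Otherwise $\operatorname{rk}(e/s)=3$, so $e$ is independent from $\xi$ over $s$. Let $f'$ realise $\operatorname{stp}(f/s)$, independently from $\xi\lambda\eta$ over $s$. Then $f'\ne f$. By stationarity, $f$ and $f'$ have the same type over $se$. Hence $\eta'=(\mu-f')/\lambda$ has rank 1, as $\eta$ does.

The pair $(\lambda,\eta)$ is independent from $(f,f')$, and $\lambda=(f-f')/(\eta'-\eta)$. Therefore
$$3=\operatorname{rk}(\lambda,\eta/f,f')\le\operatorname{rk}(\eta,\eta')\le2.$$
This contradiction proves the claim.

So $e$ has rank 4 and is independent from each pair $s$. Moreover $\operatorname{rk}(\xi/e)=10+3-4=9$. Choose an $e$-definable set $\Delta_e$ of flags that has rank 9 and contains $\xi$.

**Step 3: the sequence.** Let $(a_i,b_i)_{i<\omega}$ be a Morley sequence in $\operatorname{stp}(ab/\ell e)$. Each flag $(a_i,\ell,b_i)$ lies in $\Delta_e$. For $i\ne j$, Step 2 gives
$$\operatorname{rk}(a_i,\ell,b_j/e)=8+1+1=10.$$
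Hence $(a_i,\ell,b_j)\notin\Delta_e$. This flag has rank at most 10 without the parameter $e$. So it is independent from $e$, and $a_i,b_j$ are independent over $\ell$. By stationarity of strong types, it has the same type as $\xi$.

Thus for all $i,j$, including $i=j$, the flag $(a_i,\ell,b_j)$ realises $\operatorname{tp}(\xi)$, and the pair $(a_i,b_j)$ is independent from $e$.

**Step 4: both signs.** Let $e'$ be an independent realisation of $\operatorname{tp}(e)$, and let $\Delta_{e'}$ be the corresponding conjugate of $\Delta_e$. Let $M_1$ be a countable model containing $M_0,e,e'$. Let $r$ be the unique nonforking extension of $\operatorname{tp}(ab/M_0)$ to $M_1$, and put
$$\chi=\mathbf 1_{\Delta_e}-\mathbf 1_{\Delta_{e'}}.$$

Take a copy over $e$ of the configuration from Step 3 that is independent from $M_1$ over $e$. All its pairs $(a_i,b_j)$ realise $r$. The configuration is also independent from $e'$. Its flags therefore have rank 10 over $e'$ and avoid $\Delta_{e'}$. This gives the case $\varepsilon=1$. Exchanging $e$ and $e'$ gives $\varepsilon=-1$. ∎

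From now on $T_0$ includes constants for $M_1$. It remains good and uncountably categorical. Write $\chi_\ell(a,b)=\chi(a,\ell,b)$.

## 6. The cover

We define a theory $T$ with sorts $P,\widetilde A,\widetilde B$. Elements of $V$ are represented by their tuples of coefficients. The axioms are as follows.

- **(T1)** $P$ is a model of $T_0$.
- **(T2)** There are surjections $\pi:\widetilde A\to A$ and $\pi:\widetilde B\to B$. The additive group $V$ acts on both sorts. It preserves every fibre of $\pi$ and acts simply transitively on it.
- **(T3)** There is a $K$-valued function $h(x,y)$, defined when $(\pi x,\pi y)\in W$, such that
$$h(u+x,w+y)=h(x,y)+u(\pi y)+w(\pi x)\qquad(u,w\in V).$$
- **(T4)** For every line $\ell$, every $\omega\in Z_\ell$, and every choice of lifts $\tilde v$ of the vertices in its support,
$$\sum_{(a,b)}\omega(a,b)\big(h(\tilde a,\tilde b)-\chi_\ell(a,b)\big)=0.$$

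Condition (T4) is a first-order axiom scheme, with one axiom for each size of the support.

For a set-theoretic section $s$ of $\pi$, put $\gamma_s(a,b)=h(s(a),s(b))$. By (T3), changing $s$ changes $\gamma_s$ by a trivial function, and every trivial function arises in this way. By (4.1), axiom (T4) says exactly that $\gamma_s|_{W_\ell}-\chi_\ell$ is trivial for every $\ell$.

**Proposition 6.1.** *Every model of $T_0$ is the $P$-part of a model of $T$. Every isomorphism between the $P$-parts of two models of $T$ extends to the whole models. Consequently, $T$ is complete and uncountably categorical, and it induces no new definable sets on $P$.*

*Proof.* Given a model of $T_0$, take $\gamma$ from Corollary 4.3. Set $\widetilde A=A\times V$ and $\widetilde B=B\times V$, and define
$$h\big((a,u),(b,w)\big)=\gamma(a,b)+u(b)+w(a).$$
This is a model of $T$.

Given two models of $T$ and an isomorphism between their $P$-parts, identify the $P$-parts and choose sections $s,s'$. By Corollary 4.3, $\gamma_s-\gamma_{s'}$ is trivial. After changing $s'$, we may assume that $\gamma_s=\gamma_{s'}$. Then $u+s(v)\mapsto u+s'(v)$ extends the identity of $P$ to an isomorphism.

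A model of $T$ has the same cardinality as its $P$-part. So $T$ is uncountably categorical, and hence complete.

In a saturated model, tuples from $P$ with the same $T_0$-type are conjugate under an automorphism of $P$. This automorphism extends, so the tuples have the same $T$-type. The last assertion follows from compactness and (SE). ∎

For $t\in\{0,1\}$, let $p_t(x;y)$ say that $x\in\widetilde A$, $y\in\widetilde B$, $(\pi x,\pi y)\models r$, and $h(x,y)=t$.

**Proposition 6.2.** *Each $p_t$ determines a complete type, and $p_0\to p_1\to p_0$. Hence $T$ is not equational.*

*Proof.* Take two realisations of $p_t$ in a saturated model. By Proposition 6.1, after applying an automorphism we may assume that they lie over the same edge $(a,b)$. They then have the form $(x,y)$ and $(u+x,w+y)$, where $u(b)+w(a)=0$. Put
$$F(X,Y)=u(Y)-w(X)+w(a).$$
Translate the fibre over each $a'\in A$ by $F(a',\cdot)$, and the fibre over each $b'\in B$ by $-F(\cdot,b')$. By (T3), this preserves $h$, so it is an automorphism fixing $P$. It sends $(x,y)$ to $(u+x,w+y)$. Thus $p_t$ is complete.

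Now take $\ell,a_i,b_i$ from Lemma 5.1, for a given sign $\varepsilon$. By (T4), we can choose a section $s$ with $\gamma_s=\chi_\ell$ on $W_\ell$. Then
$$h(s(a_i),s(b_j))=\varepsilon\delta_{ij}.$$
For $\varepsilon=1$, this gives $p_0\to p_1$. For $\varepsilon=-1$, add the constant polynomial 1 to every $s(a_i)$. The values become $1-\delta_{ij}$, which gives $p_1\to p_0$. Apply Lemma 2.1. ∎

We now have a non-equational theory of finite rank. Regard it as one-sorted by taking the disjoint union of its sorts. To apply fusion again, we need the DMP.

**Proposition 6.3.** *The theory $T$ is good.*

*Proof.* Rank is finite and definable because $T$ is uncountably categorical. For degree, it suffices to prove the following.

> If a member $X=X_c$ of a definable family has degree 1, then some formula in $\operatorname{tp}(c)$ guarantees that $X_{c'}$ has degree 1 whenever $c'$ satisfies it.

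Indeed, a set of degree $d$ can be partitioned, using additional parameters, into $d$ sets of full rank and degree 1. Quantifying out these parameters shows that degree is locally constant on the space of parameter types. It is then definable by compactness. In proving the displayed statement, we may likewise enlarge $c$.

Work in a large saturated model. After discarding a set of smaller rank, we may assume that $X$ lies in a single product of the original sorts. Apply $\pi$ coordinatewise, using the identity on $P$. The fibres of this map on the product are torsors under $V^k$, for some $k$. For $b\in\pi(X)$, let $X(b)=X\cap\pi^{-1}(b)$, and put
$$H_b=\{u\in V^k:\lambda u+X(b)=X(b)\text{ for every }\lambda\in K\}.$$
This is a $K$-subspace of $V^k$.

Declare two elements of $X$ equivalent if they lie over the same $b$ and differ by an element of $H_b$. This relation $\sim$ is definable uniformly in $c$. For every value of $c$, each class is in definable bijection with a power of $K$, so it has degree 1.

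An automorphism fixing $P$ pointwise translates the fibre over each vertex $v$ by some $u_v\in V$. The families $(u_v)$ that occur are exactly those satisfying $u_a(b)+u_b(a)=0$ on all edges. Fixing $c$ adds finitely many conditions $u_v=0$. The automorphisms fixing $P$ and $c$ therefore form a $K$-vector space. They all preserve $X$, so they fix every $\sim$-class. By (SE), every class lies in $\operatorname{dcl}^{\rm eq}(P,c)$.

Let $x$ be generic in $X$ over $c$. Write $x/{\sim}=g(z)$, where $z$ is a tuple from $P$ and $g$ is a $c$-definable partial function. Enlarge $c$, independently from $xz$, so that $\operatorname{tp}(z/c)$ is stationary. Choose a $c$-definable set $Q\ni z$ of tuples from $P$, of rank $\operatorname{rk}(z/c)$ and degree 1.

Shrink $Q$ so that $g$ maps it into $X/{\sim}$ and all the classes in $g(Q)$ have the same rank. Then keep only those fibres of $g|_Q$ that have the same rank as the fibre containing $z$. Let $Y=g(Q)$, and let $X'\subseteq X$ be the union of the classes in $Y$. We now have:

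1. $Q$ has degree 1.
2. The map $g:Q\to Y$ is surjective, with fibres of constant rank.
3. The quotient map $X'\to Y$ has fibres of constant rank.
4. $\operatorname{rk}(X\setminus X')<\operatorname{rk}X$, because $x\in X'$.

By Proposition 6.1, $Q$ is defined by a $T_0$-formula with parameters from $P$. Add these parameters to $c$. Condition 1 is now first-order in $c$, because $T_0$ is good. Conditions 2–4 are first-order because rank is definable.

For any parameter satisfying these conditions, (D) shows first that $Y$ has degree 1 and then that $X'$ has degree 1. By condition 4, so does $X$. ∎

## 7. Proofs of the main results

### Proof of Theorem A

We first describe $p_0,p_1$ as generic types. Since $r$ is a type over a model of $T_0$, it contains a $\emptyset$-definable set $\Theta\subseteq W$ of the same rank and of degree 1. Put
$$\Omega_t=\{(x,y):(\pi x,\pi y)\in\Theta,\ h(x,y)=t\}.$$
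Each fibre of $\Omega_t\to\Theta$ is in definable bijection with a hyperplane in $V^2$. By (D), $\Omega_t$ has degree 1. A generic element of $\Omega_t$ projects to a realisation of $r$. Since $p_t$ is complete, it is the generic type of $\Omega_t$.

Let $T'$ be a countable strongly minimal theory with the DMP, and let $D\models T'$. Let $\rho$ and $d$ be the rank and degree of $T$. The set
$$\{1,\dots,d\}\times D^\rho,$$
with the $d$ copies named and all induced structure, has a good theory of rank $\rho$ and degree $d$. Fuse this theory with $T$, using Fact 2.2 and Proposition 6.3. We obtain a good theory $T^*$ that preserves ranks and degrees from both theories.

Identify $D$ with the diagonal of the first copy of $D^\rho$. It remains strongly minimal in $T^*$, and the whole universe lies in its definable closure. In particular, rank is additive in $T^*$.

Let $p_t^*$ be the unique generic type of $\Omega_t$ in $T^*$. Clearly $p_0^*\ne p_1^*$. We claim that
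$$p_0^*\to p_1^*\to p_0^*.$$

Consider the $T$-type of a finite tuple $(x_i,y_i)_{i<k}$ witnessing $p_0\to p_1$. Ranks of $T$-formulas are preserved. By compactness, this type has a realisation $z$ with $\operatorname{rk}_{T^*}(z)=\operatorname{rk}_T(z)$. For every subtuple $w$ of $z$,
$$\operatorname{rk}_{T^*}(w)\le\operatorname{rk}_T(w),\qquad \operatorname{rk}_{T^*}(z/w)\le\operatorname{rk}_T(z/w).$$
Additivity in both theories forces equality in both inequalities. So in $z$, the pair $(x_i,y_j)$ realises $p_0^*$ when $i\ne j$ and $p_1^*$ when $i=j$. This proves the first arrow. The proof of the second is the same.

Let $T^\sharp$ be the theory of $D$ with all relations that are $\emptyset$-definable in $T^*$. It is a countable strongly minimal expansion of $T'$. By (SE), it inherits the DMP from $T^*$.

Let $\iota$ be the projection from the universe of $T^*$ to $D^\rho$. Let $q_t$ be the $T^\sharp$-type of $(\iota x;\iota y)$, where $(x,y)\models p_t^*$. Applying $\iota$ to the witnessing sequences gives $q_0\to q_1\to q_0$.

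The relation $p_0^*\to p_1^*$ implies that these two types have the same restriction to $x$ and the same restriction to $y$. So they place $x$ in the same copy of $D^\rho$, and likewise $y$. Since $\iota$ is a $\emptyset$-definable bijection on each copy, $q_0\ne q_1$. By Lemma 2.1, $T^\sharp$ is not equational.

Algebraically closed fields have the DMP [H], which gives the last assertion of the theorem. ∎

### Proof of Corollary B

Every strongly minimal theory is 1-equational. To see this, let $\varphi(x;y)$ have $|x|=1$. There is a formula $\psi(y)$ saying that $\varphi(x,y)$ has finitely many solutions. The formulas
$$\alpha=\varphi\wedge\psi,\qquad\beta=\neg\varphi\wedge\neg\psi$$
have only finite instances, so they are equations. The formula $\psi$ is also an equation, since it does not involve $x$. Finally, $\varphi$ is equivalent to $\alpha\vee(\neg\psi\wedge\neg\beta)$. Thus $T^\sharp$ proves the first assertion.

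Identifying variables within $x$, or within $y$, preserves equations. By using dummy variables, we see that $(n+1)$-equationality implies $n$-equationality. So there is a largest $n\ge1$ for which $T^\sharp$ is $n$-equational.

The induced structure on $D^n$ is almost strongly minimal and 1-equational. If it were 2-equational, then $T^\sharp$ would be $2n$-equational, contrary to the choice of $n$. ∎
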